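\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\ALG}{\textsc{Alg}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\title{Online Bin Packing Below 14/9,\\ and the Price of Average-Case Optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no online bin packing algorithm is optimal both in the worst case and on every input distribution. An algorithm that is optimal on average for all distributions has competitive ratio at least $14/9$. Our main theorem is that this bound can be beaten: for every $\varepsilon>0$ there is a deterministic online algorithm with competitive ratio at most $1.5555+\varepsilon$. The best previous upper bound was $1.57822$, and the best lower bound is $1.54278$. The algorithm, which we call Interval Fit, does not belong to the Harmonic family. It treats items as intervals and obtains their positions from the minimax theorem. The analysis chooses a weighting function by backward induction on the decision tree of a random adversary, and can be checked without a computer.
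\end{abstract}

\section{Introduction}

In the classic online bin packing problem, items with sizes in $(0,1]$ are presented one at a time. Each must be assigned to a bin of capacity 1 before the next one is seen. We write $\ALG(\sigma)$ for the number of bins that an algorithm uses on a sequence $\sigma$, and $\OPT(\sigma)$ for the smallest possible number.

Worst-case performance is measured by the (asymptotic) \emph{competitive ratio}, the infimum of all $R$ such that $\ALG(\sigma)\le R\cdot\OPT(\sigma)+O(1)$. For a randomized algorithm the left side is an expectation. Let $R^*$ be the infimum of the competitive ratios of deterministic online algorithms. First Fit and Best Fit have ratio $1.7$ \cite{JDUGG}. Lee and Lee's Harmonic algorithm reaches $1.691$ \cite{LL}, and its descendants include Harmonic++ \cite{Seiden}, the algorithm of Heydrich and van Stee \cite{HvS}, and Advanced Harmonic \cite{AH}. A recent retuning of the last gives $R^*<1.57822$ \cite{Martin}. In the other direction, work of Yao \cite{Yao}, van Vliet \cite{vV} and others has led to $R^*>1.54278$ \cite{LB}.

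For average-case performance, the $n$ item sizes are drawn independently from a distribution $\mathcal D$. The \emph{average ratio} for $\mathcal D$ is $\limsup_{n}E[\ALG]/E[\OPT]$. We call an algorithm \emph{universally optimal} if its average ratio is 1 for every $\mathcal D$. Rhee and Talagrand \cite{RT} showed that such online algorithms exist, and Ayyadevara et al.\ \cite{ADKS} gave efficient ones with average ratio $1+\varepsilon$.

Coffman, Garey and Johnson \cite{CGJ} observed that improvements in the worst case appeared to be paid for in the average case. Kamali and L\'opez-Ortiz \cite{KL} showed that for the uniform distribution this need not happen. Their Refined Harmonic Match algorithm has competitive ratio $1.636$ and the expected waste of Best Fit. This leaves the question of whether the two goals ever really conflict, or whether one algorithm can be best in both senses. Table~\ref{tab:results} lists the relevant bounds.

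\begin{table}[t]
\centering
\begin{tabular}{|l|c|}
\hline
Algorithm or lower bound & Competitive ratio\\
\hline\hline
First Fit, Best Fit \cite{JDUGG} & $1.7$\\
Harmonic \cite{LL}, Harmonic Match \cite{KL} & $\to 1.691$\\
Refined Harmonic Match \cite{KL} & $\le 1.636$\\
Harmonic++ \cite{Seiden} & $\le 1.58889$\\
Advanced Harmonic \cite{AH} & $\le 1.57829$\\
Advanced Harmonic, retuned \cite{Martin} & $\le 1.57822$\\
\textbf{Every universally optimal algorithm} & $\mathbf{\ge 14/9=1.55555\ldots}$\\
\textbf{Interval Fit} & $\mathbf{\le 1.5555+\varepsilon}$\\
Every deterministic algorithm \cite{LB} & $\ge 1.54278$\\
\hline
\end{tabular}
\caption{Bounds for online bin packing. The bold rows are proved in this paper.}
\label{tab:results}
\end{table}

\subsection*{Contribution}

We prove that $R^*\le 1.5555$ (Theorem~\ref{thm:upper}). This removes about $64\%$ of the gap between the known bounds. We also show that a universally optimal algorithm has competitive ratio at least $14/9$ (Theorem~\ref{thm:lower}). Since $1.5555<14/9$, the conflict between the two goals is real (Corollary~\ref{cor:sep}).

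Almost all of the work is in the upper bound. The lower bound is the three-list argument of Yao \cite{Yao}, with the first list weighted differently. It separates the two goals only in combination with an algorithm whose ratio is below $14/9$.

The upper bound has three steps. First, we replace bins by intervals. The algorithm gives each item a position in $[0,1)$, and the number of bins is bounded by the number of intervals that a descending line can meet. Second, the minimax theorem lets us assume that the input and the line are drawn from a known distribution, so that each item can be placed greedily. Third, we charge the greedy cost to a random weighting function, built from the end of the input backwards.

The first step is a form of patience sorting \cite{AD} and of Dilworth's theorem \cite{Dil}. With a constant line, its objective would be that of demand strip packing \cite{DSP}. Families of weighting functions and grouping of tiny items are standard tools \cite{Seiden,AH}, and linear programming duality is the usual source of lower bounds for this problem \cite{vV}. Our proof establishes that the algorithm exists. We make no claim about its running time, and its additive constant is large.

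\section{Interval Fit Algorithm}

Fix an integer $N$. In this section and the next, sizes, positions and heights are multiples of $1/N$, called \emph{grid points}. General sizes are handled in the proof of Theorem~\ref{thm:upper}.

A \emph{slot} for an item of size $x$ is an interval $[\ell,\ell+x)\subseteq[0,1)$, where $\ell$ is a grid point. Interval Fit first chooses a slot for the arriving item, by a rule obtained in Lemma~\ref{lem:minimax}. The \emph{top} of a bin is the right endpoint of the slot of its last item. An item with slot $[\ell,\ell+x)$ goes into a bin with the largest top that is at most $\ell$, or into a new bin if there is none. The slots in a bin are disjoint, so the packing is feasible.

A \emph{line} is a sequence $h_1\ge h_2\ge\dots\ge h_n$ of grid points in $[0,1)$. It \emph{meets} the $i$th item if $h_i$ lies in the slot of that item.

\begin{lemma}\label{lem:line}
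If Interval Fit uses $b$ bins, then some line meets at least $b$ items.
\end{lemma}

\begin{proof}
Let $\Phi_i(y)$ be the number of bins with top greater than $y$ after $i$ items. We show by induction that for every grid point $y\in[0,1)$, some line $h_1\ge\dots\ge h_i\ge y$ meets at least $\Phi_i(y)$ items. The lemma is the case $y=0$.

Suppose that item $i$ has slot $[\ell,\ell+x)$ and enters a bin with top $c$, where $c=0$ for a new bin. Then $\Phi$ grows by one on $[c,\ell+x)$ and is unchanged elsewhere. If $y\in[c,\ell)$, then $\Phi_{i-1}(y)=\Phi_{i-1}(\ell)$, because no top lies in $(c,\ell]$. We extend the line for $(i-1,\ell)$ by $h_i=\ell$. In all other cases we extend the line for $(i-1,y)$ by $h_i=y$.
\end{proof}

A \emph{scenario} is a finitely supported probability distribution on pairs $(\sigma,h)$, where $\sigma$ is an input and $h$ is a line of the same length. A \emph{node} $v$ is a nonempty prefix of one of these inputs. Let $x_v$ be its last item and $|v|$ its length. For a set $J$, let $\mu_v(J)$ be the probability that $\sigma$ begins with $v$ and $h_{|v|}\in J$. Define
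\[
\cost(v)=\min\{\mu_v(J): J\text{ is a slot for }x_v\}.
\]

Let $\mathcal W$ be a family of functions $W:(0,1]\to[0,1]$, and write $W(\sigma)$ for the total weight of the items of $\sigma$. Suppose that the probability mass of each pair $(\sigma,h)$ is divided into finitely many \emph{pieces}, and that each piece is given a function $W\in\mathcal W$. A piece \emph{passes through} $v$ if its input begins with $v$, and its \emph{height} there is $h_{|v|}$. The \emph{payment} at $v$ is the sum of $W(x_v)$ over the pieces through $v$. All sums over pieces are weighted by mass. The node is \emph{paid} if its payment is at least $\cost(v)$.

\begin{lemma}\label{lem:minimax}
Suppose that in every scenario the pieces and their functions can be chosen so that all nodes are paid. Then there is a deterministic online rule for choosing slots with which Interval Fit uses at most $\sup_{W\in\mathcal W}W(\sigma)+2N^4$ bins on every $\sigma$.
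\end{lemma}

\begin{proof}
Let $W^*(\sigma)=\sup_W W(\sigma)$. A \emph{fractional rule} assigns to every nonempty sequence a probability distribution on the slots for its last item. Let $H(\sigma,h)$ be the expected number of items of $\sigma$ that $h$ meets under the rule. It is linear in the rule.

Against a fixed scenario, choosing a cheapest slot at every node gives $E[H]=\sum_v\cost(v)$. This is at most the sum of all payments, which is at most $E[W^*]$. There are finitely many pairs of length at most $n$. By the minimax theorem, one fractional rule therefore satisfies $H(\sigma,h)\le W^*(\sigma)$ for all of them. The set of fractional rules is compact in the product topology, and each of these constraints is closed. So one rule satisfies them for all $n$.

To make the rule deterministic, keep a counter for each size and each slot for that size. When an item arrives, add the probabilities given by the rule to the counters of its size. Use the slot with the largest counter, and subtract 1 from that counter. After each step the counters of one size sum to zero and exceed $-1$, so they are less than $N$. There are at most $N^2$ counters, and a line splits into at most $N$ constant stretches. Hence a line meets at most $H(\sigma,h)+N\cdot N^2\cdot 2N$ items. Now apply Lemma~\ref{lem:line}.
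\end{proof}

We will repeatedly use the following consequence of the definition of $\cost(v)$.
\begin{quote}
$(*)$ If $J_1,\dots,J_k$ are slots for $x_v$, and the payment is at least $\sum_j w_j\mu_v(J_j)$ with $w_j\ge0$ and $\sum_j w_j\ge1$, then $v$ is paid.
\end{quote}

\section{Worst-Case Analysis}

We call an item \emph{small} if its size is in $(0,1/6]$, \emph{intermediate} in $(1/6,1/3]$, \emph{medium} in $(1/3,1/2]$, and \emph{large} in $(1/2,1]$. We write $z^+=\max\{z,0\}$ and set
\[
r=1.5555,\qquad a=r-1,\qquad t_0=a/r=0.35711\ldots,\qquad t_1=0.465 .
\]

\subsection{Weighting Functions}

A function in our family $\mathcal W$ is specified by a \emph{threshold} $t\in[t_0,t_1]\cup\{\infty\}$ and a \emph{colour}. Blue favours small items and red favours medium items. Lowering the threshold moves weight from large items to the others.

For $t=\infty$, large items have weight 1. On $(0,1/2]$ the blue function is $f(x)=0.88x+\beta(x)$, with the following bonus.
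\[
\begin{array}{c|cccccc}
x&(0,\frac19]&(\frac19,\frac17]&(\frac17,\frac14]&(\frac14,\frac5{14}]&(\frac5{14},\frac7{18}]&(\frac7{18},\frac12]\\[2pt]\hline
\beta(x)&0&0.0149&0.0299&0.0856&0.1006&0.1155
\end{array}
\]
The red function $g$ equals $f$ on intermediate items. Elsewhere on $(0,1/2]$ it is $g(x)=0.3x+\gamma(x)$.
\[
\begin{array}{c|cccc}
x&(0,\frac1{15}]&(\frac1{15},\frac1{10}]&(\frac1{10},\frac16]&(\frac13,\frac12]\\[2pt]\hline
\gamma(x)&0&0.012&0.024&0.3815
\end{array}
\]
For finite $t$, let
\[
\rho(t)=\min\Big\{\frac at,\ \frac{0.2499}{t-1/4}\Big\},\qquad
\delta(t)=\min\Big\{\rho(t),\ \frac{0.074}{t-1/3}\Big\}.
\]
Both are nonincreasing, and $\rho(t)=a/t$ for $t\le0.45$. Also $1.16\le\rho(t)\le r$ and $\delta(t)\ge0.56$. The blue function with threshold $t$ is
\[
W(x)=\begin{cases}
\rho(t)\,x& x\le1/4,\\
a+\rho(t)(x-t)&1/4<x\le1/2,\\
1-\rho(t)(1-x-t)^+&x>1/2.
\end{cases}
\]
The red function is the same, except that $\delta(t)$ replaces $\rho(t)$ for small and medium items. For $t=t_0$ the two colours coincide, and $W(x)=rx$ for $x\le1/2$. We call this function \emph{neutral}.

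\begin{lemma}\label{lem:bin}
For every $W\in\mathcal W$, a set of items that fits in one bin has weight at most $r$.
\end{lemma}

\begin{proof}
The formulas give $W(x)\le rx$ for $x\le1/2$. So assume that the bin contains a large item, of size $1-u$. The other items have total size at most $u<1/2$, and at most one of them exceeds $1/4$.

For $f$, it suffices that their bonuses sum to at most $a-0.44=0.1155$. If no item exceeds $1/4$, this follows from $\beta(x)\le0.21x$ on $(0,1/4]$. Otherwise, depending on which of the last three ranges contains that item, the remaining items have total size less than $1/4$, $1/7$ or $1/9$. Their bonuses then sum to at most $0.0299$, $0.0149$ or $0$, respectively.

For $g$, if there is no medium item we use $g\le f$ on $(0,1/3]$. If there is one, the remaining items have total size less than $1/6$, so their bonuses sum to at most $0.024$. The total is at most $0.15+0.3815+0.024=a$.

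For finite $t$ we have $\rho(t)t\le a$. The other items therefore weigh at most $a+\delta(t)(u-t)$ if $W$ is red and there is a medium item, and at most $a+\rho(t)(u-t)$ otherwise. The large item weighs $1-\rho(t)(u-t)^+$.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $W\in\mathcal W$ and $x\le1/2$.
\begin{enumerate}
\item[(a)] $W(x)\ge f(x)$ if $1/6<x\le7/18$. Also $W(x)\ge1-a$ if $x>7/18$, and $W(x)\ge1/2$ if $x>t_1$.
\item[(b)] If $W$ is blue or neutral, then $W(x)\ge f(x)$ for small $x$. If $W$ is red or neutral, then $W(x)\ge g(x)$ for small and medium $x$.
\item[(c)] Suppose that the threshold of $W$ is at most $t\le t_1$. Then $W(x)\ge\delta(t)x$. If $x$ is intermediate or $W$ is blue, then $W(x)\ge\rho(t)x$. If $x$ is medium and $t\le\max\{x,t_0\}$, then $W(x)\ge\min\{rx,a\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $f(x)\le1.09x$ on $(0,1/4]$, $g(x)\le0.54x$ on $(0,1/6]$, and $f\le g$ on $(1/3,7/18]$. The definitions of $\rho$ and $\delta$ give
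\begin{align*}
a+\rho(t)(x-t)&\ge0.3056+1.16(x-1/4)&&\text{for }x>1/4,\\
a+\delta(t)(x-t)&\ge0.4815+0.56(x-1/3)&&\text{for }x>1/3.
\end{align*}
Comparing with the tables proves (a) and (b). Part (c) follows from $\delta(t)t\le\rho(t)t\le a$ and the monotonicity of $\rho$ and $\delta$.
\end{proof}

A medium item of size $x\le7/18$ will need more weight than $f$ gives it. For these sizes define
\[
\omega(x)=\min\{rx,a\},\qquad D(x)=1-\omega(x)-f(x),\qquad G(x)=g(x)-f(x).
\]
Here $D$ is the shortfall and $G$ is the gain from the colour red. Note that $0<D(x)<f(x)$. To bound $D/G$ we use the continuous nondecreasing function
\[
K(h)=\min\{1,\ \max\{0,\ 7h-1.497,\ 14h-3.497\}\}.
\]
It equals $0$ for $h\le0.213$, equals $0.503$ at $h=2/7$, and equals $1$ for $h\ge0.322$.

\begin{lemma}\label{lem:K}
For $1/3<x\le7/18$ we have $D(x)\le K(1-2x)\,G(x)\le G(x)$.
\end{lemma}

\begin{proof}
Since $g(x)\ge0.4815\ge1-\omega(x)$, we have $D\le G$. Let $w=|x-5/14|$. If $x\le5/14$, then $K(1-2x)=\min\{1,0.503+28w\}$, $G\ge0.08875$ and $D\le0.04462+2.44w$, which proves the claim. If $x>5/14$, then $K(1-2x)=0.503-14w$. Expanding gives $K(1-2x)G-D\ge0.0074-0.45w+8w^2$, and this quadratic has no real root.
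\end{proof}

\subsection{Choosing the Weights}

Fix a scenario. Initially each pair $(\sigma,h)$ is one piece, uncoloured and with threshold $\infty$. We process the nodes in order of decreasing length, that is, backwards in time. At a node we may split pieces, lower thresholds, and colour uncoloured pieces. A piece with threshold $t_0$ is \emph{neutral}, and is no longer counted as red, blue or uncoloured. At the end, the uncoloured pieces become blue. Thresholds never increase and colours never change, so Lemma~\ref{lem:weights} bounds the final weights in terms of the current state.

Consider a node $v$, and write $\mu=\mu_v$. In what follows, all pieces pass through $v$, and $h$ and $t$ denote the height and the current threshold of a piece. Let $B$ and $Q$ be the total masses of the blue and the red pieces. The \emph{credit} of a piece is
\[
e=\begin{cases}K(h)&t=t_0,\\ K(\min\{h,1-2t\})&t_0<t\le t_1,\\ 0&t=\infty.\end{cases}
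\]
It does not decrease when $h$ is raised or $t$ is lowered. We maintain three invariants.
\begin{enumerate}
\item[(I1)] $\sum_{t<u}\rho(t)(u-t)\le\frac34\,\mu[1-u,1)$ for each grid point $u\in(0,1/2)$. The sum is over the pieces with threshold less than $u$.
\item[(I2)] $D(y)\,B\le f(y)\,\mu[2y,1)$ for each grid point $y\in(1/3,7/18]$.
\item[(I3)] Every red piece has height at least $11/18$, and $Q\le\sum(e-\lambda)^++\lambda\,\mu[11/18,1)$ for $\lambda\in\{0,1/4\}$.
\end{enumerate}
These limit how far later items may commit the pieces. Invariant (I1) protects earlier large items, (I2) protects earlier medium items, and (I3) protects earlier small items.

Let $x=x_v$. If $x$ is large, we do nothing. Otherwise we proceed as follows.

\medskip\noindent\textbf{Step 1.} For each piece let $t'=\max\{h,x,t_0\}$. Consider the pieces with $t'\le t_1$ and $t'<t$. Lower the threshold to $t'$ on the same fraction of each of them, taking the largest fraction for which (I1) holds. The step is \emph{complete} if this fraction is 1. If it is not complete, we skip Step 2.

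\medskip\noindent\textbf{Step 2.} If $x$ is small, colour blue the same fraction of each uncoloured piece, taking the largest fraction for which (I2) holds.

If $1/3<x\le7/18$, let
\[
\kappa=K(1-2x),\qquad p=\min\{\mu[1-2x,x),\ \mu[1-x,1)\},
\]
and let $m$ be the mass of the red or neutral pieces with height at least $x$. If $m<\kappa p$, colour red uncoloured mass of height at least $1-x$, until $m=\kappa p$ or no such mass is left.

\begin{lemma}\label{lem:inv}
The invariants hold at $v$ before and after $v$ is processed.
\end{lemma}

\begin{proof}
Before $v$ is processed, each piece through $v$ either passes through exactly one node of length $|v|+1$, or ends at $v$ and is untouched. Its height at $v$ is at least its height at the longer node. Both sides of each inequality are additive over pieces. The left sides do not depend on heights, and the right sides are nondecreasing in them. So the invariants are inherited.

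Step 1 preserves (I1) by construction. It does not increase $B$ or $Q$, and it decreases no credit. Colouring blue affects only (I2), which it preserves by construction.

Suppose that some mass is coloured red. Its height is at least $1-x\ge11/18$, and afterwards $Q\le m\le\kappa p$. Since Step 1 was complete, each piece with height in $[1-2x,x)$ has $t\le\max\{x,t_0\}$, and hence $e\ge\kappa$. Therefore
\[
Q\le(\kappa-\lambda)^+\mu[1-2x,x)+\lambda\,\mu[1-x,1),
\]
which implies (I3).
\end{proof}

It remains to show that $v$ is paid.

\begin{lemma}\label{lem:large}
If $x$ is large, or if Step 1 is not complete, then $v$ is paid.
\end{lemma}

\begin{proof}
Let $x=1-u$ be large, and put $L=\mu[0,u)$ and $T=\mu[1-u,1)$. The slots $[0,x)$ and $[u,1)$ show that $\cost(v)\le\mu[0,1)-\max\{L,T\}$. A piece with final threshold $t$ pays $1$, less a loss of $\rho(t)(u-t)$ if $t<u$. This loss is at most $r(1/2-t_0)<1/4$. A piece with height at least $u$ also has height at least $u$ at the nodes processed after $v$, so those nodes cannot increase its loss. By (I1), the total loss is at most $L/4+3T/4\le\max\{L,T\}$.

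Now suppose that Step 1 is not complete. Then (I1) is tight for some $u>x$, since lowering a threshold to $t'\ge x$ affects only the inequalities with $u>t'$. We claim that
\[
\rho(t)(u-t)\le\tfrac38\,u\,\delta(t)\qquad\text{for }t<u\le1/2.
\]
After dividing by $u$, it is enough to check $u=1/2$. If $\delta(t)=\rho(t)$, the claim follows from $1/2-t_0<3/16$. Otherwise it follows from $\rho(t)(1/2-t)(t-1/3)\le r/144<\frac3{16}\cdot0.074$.

By Lemma~\ref{lem:weights}(c) and the tightness of (I1), the payment is at least
\[
x\sum_{t<u}\delta(t)\ \ge\ \frac{2x}{u}\,\mu[1-u,1).
\]
The interval $[1-u,1)$ contains $\lfloor u/x\rfloor\ge u/(2x)$ disjoint slots, so $(*)$ applies.
\end{proof}

\begin{lemma}\label{lem:medium}
If $x$ is intermediate or medium and Step 1 is complete, then $v$ is paid.
\end{lemma}

\begin{proof}
Let $x$ be intermediate, and consider the slots $[(j-1)x,jx)$. By Lemma~\ref{lem:weights}, every piece pays at least $f(x)$, and the pieces in the first slot pay $rx$. If $x\le0.225$, the pieces in the second slot pay at least $\rho(\max\{2x,t_0\})x=\min\{rx,a/2\}$. The sum of the weights in $(*)$ is bounded as follows.
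\[
\begin{array}{lll}
1/4<x\le1/3:& rx+2f(x)&>0.38887+0.6112,\\
0.225<x\le1/4:& rx+3f(x)&>0.349+0.683,\\
1/5<x\le0.225:& rx+a/2+2f(x)&>0.3111+0.2777+0.4118,\\
1/6<x\le1/5:& rx+\min\{rx,a/2\}+3f(x)&>0.518+0.529.
\end{array}
\]
Each bound exceeds 1.

If $x>7/18$, use the slots $[0,x)$ and $[1-x,1)$. Their pieces pay at least $a$ and $1-a$, respectively, if $x\le t_1$. They all pay at least $1/2$ if $x>t_1$.

Finally let $1/3<x\le7/18$, and omit the argument $x$ from $\omega,f,D,G$. Recall that $\omega+f+D=1$. By Lemma~\ref{lem:weights}, the payment is at least
\[
\omega\,\mu[0,x)+f\,\mu[x,1)+Gm,
\]
where $m$ is taken after Step 2.

Suppose that $m\ge\kappa p$. Then $Gm\ge Dp$ by Lemma~\ref{lem:K}. If $p=\mu[1-x,1)$, apply $(*)$ to $[0,x)$ and $[1-x,1)$ with weights $\omega$ and $f+D$. If $p=\mu[1-2x,x)$, apply it to $[0,x)$, $[1-2x,1-x)$ and $[1-x,1)$ with weights $\omega$, $D$ and $f$, using $D\le f$.

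Suppose that $m<\kappa p$. Then no piece of height at least $1-x$ is uncoloured, so $m\ge\mu[1-x,1)-B$. By (I2),
\[
Gm\ \ge\ Dm\ \ge\ D\,\mu[1-x,1)-f\,\mu[2x,1).
\]
Apply $(*)$ to $[0,x)$, $[x,2x)$ and $[1-x,1)$ with weights $\omega$, $f$ and $D$.
\end{proof}

For small items we need one numerical inequality. For $0<x\le1/6$, let $k=\lfloor1/x\rfloor$ and $\Delta=f(x)-g(x)$. Let $\lambda=1/4$ if $k=6$, and $\lambda=0$ otherwise. The tables of $\beta$ and $\gamma$ give
\begin{equation}\label{eq:delta}
0.34x\le\Delta\le0.622x,\qquad
(1-\lambda)\Delta\ge0.4x\ \text{ if }k\ne9,\qquad
rx-(1-\lambda)\Delta\ge f(x).
\end{equation}
For $k=6$, the last inequality reads $0.2405x\ge0.034325$, which holds since $x>1/7$. For $1\le j\le k$, put
\[
\varphi_j=\begin{cases}
rx-\Delta\,(K(jx)-\lambda)^+& jx\le t_1,\\
f(x)& t_1<jx<11/18,\\
f(x)-\lambda\Delta& jx\ge11/18.
\end{cases}
\]

\begin{lemma}\label{lem:sum}
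For every $x\in(0,1/6]$, the sum $S(x)=\varphi_1+\dots+\varphi_k$ is at least $1$.
\end{lemma}

\begin{proof}
Let $x\le1/19$. Then $\varphi_j=x\,\psi(jx)$, where $\psi(h)=r-0.58K(h)$ for $h\le t_1$ and $\psi(h)=0.88$ for $h>t_1$. The function $\psi$ is nonincreasing, and $\int_0^1\psi>1.084$. Hence $S(x)\ge\int_x^1\psi>1.084-r/19>1$.

Let $x>1/19$, so that $6\le k\le18$. On $(\frac1{k+1},\frac1k]$, the function $S$ is continuous except at the points $t_1/j$ and $11/72$. We claim that it increases between these points. If the values $K(jx)$ are held fixed, each $\varphi_j$ has derivative at least $0.73$. The variation of $K(jx)$ subtracts at most $14j\Delta\le0.622\cdot14\cdot0.322<2.81$, and only when $jx\in(0.213,0.322)$. There is at most one such $j$ for $k\le8$, at most two for $k\le17$, and at most three for $k=18$. In each case $0.73k$ exceeds the amount subtracted.

It therefore suffices to evaluate the right limits of $S$ at $1/(k+1)$ and at the points of discontinuity. They are listed in Table~\ref{tab:S}. The smallest occurs at $x=1/7$, where it equals
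\[
\tfrac{3r}{7}+3\Big(\tfrac{0.88}7+0.0299\Big)-1.503\Big(\tfrac{0.58}7+0.0059\Big)=1.000083\ldots\qedhere
\]
\end{proof}

\begin{table}[t]
\centering
\begin{tabular}{|c|c|l||c|c|l|}
\hline
$k$ & at $1/(k+1)$ & at other points & $k$ & at $1/(k+1)$ & at other points\\
\hline\hline
6 & 1.00008 & $11/72$: 1.0140; $t_1/3$: 1.0187 & 13 & 1.0328 & \\
7 & 1.0034 & & 14 & 1.0283 & \\
8 & 1.0281 & $t_1/4$: 1.0625 & 15 & 1.0070 & $t_1/7$: 1.0550\\
9 & 1.0042 & & 16 & 1.0118 & \\
10 & 1.0088 & $t_1/5$: 1.0086 & 17 & 1.0183 & $t_1/8$: 1.0532\\
11 & 1.0062 & & 18 & 1.0183 & \\
12 & 1.0285 & $t_1/6$: 1.0151 & & & \\
\hline
\end{tabular}
\caption{Right limits of $S$, rounded down.}
\label{tab:S}
\end{table}

\begin{lemma}\label{lem:small}
If $x$ is small and Step 1 is complete, then $v$ is paid.
\end{lemma}

\begin{proof}
After Step 1, every piece with $h\le t_0$ is neutral, and every piece with $t_0<h\le t_1$ has $t\le h$. There are two cases.

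\medskip\noindent\textbf{Case 1: Step 2 leaves some mass uncoloured.} Then (I2) is tight for some $y$. Put $c=f(y)/D(y)$ and $u=1-2y$, so that $u\ge2/9>x$. The blue pieces pay at least $f(x)B=c\,f(x)\,\mu[1-u,1)$. The neutral pieces pay at least $rx\,\mu[0,t_0]$. By $(*)$, it suffices to show that
\begin{equation}\label{eq:case1}
c\,f(x)\lfloor u/x\rfloor+rx\lfloor t_0/x\rfloor\ge1.
\end{equation}
If $y\le0.35$, then $c\ge3.69$ and $u\ge0.3$. If $y>0.35$, then $c\ge6.35$. In both cases $cu\ge1.1$.

If $u\ge2x$, we use $\lfloor z\rfloor\ge2z/3$ for $z\ge2$. The left side of \eqref{eq:case1} is then at least $\frac23(0.88\cdot1.1+a)>1$. If $u<2x$, then $x>1/9$, so $f(x)\ge0.98x$. The left side is at least $(0.98c+2r)u/2$, which exceeds $1.009$ in both ranges of $y$.

\medskip\noindent\textbf{Case 2: every piece is neutral, blue or red.} For a piece with final function $W$, let
\[
U=W(x)+\Delta\cdot\mathbf 1[\text{the piece is red}]-\Delta(e-\lambda)^+,
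\]
where the colour and the credit are taken just after $v$ is processed. By (I3), the payment is at least $\sum U-\lambda\Delta\,\mu[11/18,1)$. We claim that
\begin{enumerate}
\item[(i)] $U\ge f(x)$ for every piece, and
\item[(ii)] $U\ge\varphi_j$ if the piece has height in $[(j-1)x,jx)$ and $jx\le t_1$.
\end{enumerate}
Since $f(x)\ge\lambda\Delta$, these imply that the payment is at least $\sum_j\varphi_j\,\mu[(j-1)x,jx)$. Then $(*)$ and Lemma~\ref{lem:sum} finish the proof.

A neutral piece has $U=rx-\Delta(K(h)-\lambda)^+$. This gives (ii), and \eqref{eq:delta} gives (i).

For the other pieces, note that $e\le K(1-2t_0)<0.504$. Moreover, $e>0$ implies $t<0.394$, and hence $\rho(t)\ge1.409$ and $\delta(t)\ge1.2$.

A red piece has height at least $11/18>t_1$, so only (i) concerns it. If $e=0$, then $U\ge g(x)+\Delta=f(x)$. If $e>0$, then $U\ge W(x)\ge1.2x\ge f(x)$.

For a blue piece in the situation of (ii), we have $t_0<t\le h<jx$, and so $\varphi_j=rx-(1-\lambda)\Delta$. If $e>0$, then by \eqref{eq:delta},
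\[
U\ \ge\ 1.409x-(0.504-\lambda)\Delta\ \ge\ rx-(1-\lambda)\Delta\ \ge\ f(x),
\]
which proves both claims. If $e=0$, then (i) is Lemma~\ref{lem:weights}(b), and for (ii) we have $U\ge\rho(jx)x$. For $k\ne9$ this is enough by \eqref{eq:delta}, because $\rho(jx)\ge1.16>r-0.4$. For $k=9$, the condition $jx\le t_1$ forces $jx\le4/9$, and then $\rho(jx)\ge1.24>r-0.34$.
\end{proof}

We can now combine the lemmas.

\begin{theorem}\label{thm:upper}
For every $\varepsilon>0$ there is a deterministic online bin packing algorithm with competitive ratio at most $1.5555+\varepsilon$. In particular, $R^*\le1.5555<14/9$.
\end{theorem}

\begin{proof}
Let $M$ be a multiple of $1260$ with $2r/M\le\varepsilon$, and let $N=M^3$. Items of size at most $1/M^2$ are collected by Next Fit in containers of size $1/M$. Each container is given to Interval Fit as an item when it is opened. Every other item is rounded up to a grid point and given to Interval Fit. Let $\sigma'$ be the sequence produced in this way from the input $\sigma$.

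By Lemmas \ref{lem:large}, \ref{lem:medium} and \ref{lem:small}, all nodes of every scenario are paid. By Lemma~\ref{lem:minimax}, the algorithm uses at most $\sup_W W(\sigma')+2N^4$ bins.

Fix $W\in\mathcal W$. The endpoints of the size ranges in its definition are grid points. On each range, which is closed on the right, $W$ is $r$-Lipschitz. So rounding an item of size $x>1/M^2$ adds at most $r/N\le rx/M$ to its weight. Every container except the last has unused space less than $1/M^2$ and contents of size at least $1/(2M)$. As $W$ is linear on $(0,1/15]$, the weight of such a container exceeds that of its contents by at most $2r/M$ times their size. The last container weighs at most 1. The total size of $\sigma$ is at most $\OPT(\sigma)$, so Lemma~\ref{lem:bin} gives
\[
W(\sigma')\le W(\sigma)+\frac{2r}{M}\,\OPT(\sigma)+1\le(r+\varepsilon)\,\OPT(\sigma)+1.\qedhere
\]
\end{proof}

\section{Average-Case Analysis}

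We now show that a competitive ratio below $14/9$ rules out optimal average-case performance, even on a sequence of identical items.

\begin{theorem}\label{thm:lower}
Let $\mathcal D$ be any distribution on $(1/7,3/20]$. If an online algorithm, deterministic or randomized, has competitive ratio $R$ and average ratio $\alpha$ for $\mathcal D$, then $\alpha+9R\ge15$.
\end{theorem}

\begin{proof}
Let $n$ be a multiple of 6. Present $n$ items drawn from $\mathcal D$, then $n$ items of size $0.34$, and then $n$ items of size $0.51$. Let $A_1,A_2,A_3$ be the numbers of bins in use after the three phases. The optimal costs at these times are $n/6$, at most $n/2$, and $n$, because $2(0.15+0.34)\le1$ and $0.15+0.34+0.51=1$.

Consider a nonempty bin after the second phase. Suppose that it has $j$ items from the first phase and $i$ from the second. Let $\chi=1$ if its load exceeds $0.49$, and $\chi=0$ otherwise. We claim that
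\[
\mathbf 1[j\ge1]+1+\chi\ \ge\ i+j/2 .
\]
If $i=2$, then $j\le2$ and $\chi=1$. If $i=1$, then $j\le4$, and $\chi=1$ when $j\ge2$. If $i=0$, then $j\le6$, and $\chi=1$ when $j\ge4$. The claim holds in each case.

The items of the third phase occupy $n$ distinct bins, none of which has $\chi=1$. Summing the claim over the bins gives $A_1+A_2+(A_3-n)\ge3n/2$. Taking expectations, dividing by $n$ and letting $n$ grow, we obtain $\alpha/6+R/2+R\ge5/2$.
\end{proof}

Setting $\alpha=1$ and comparing with Theorem~\ref{thm:upper} gives the separation.

\begin{corollary}\label{cor:sep}
Every universally optimal online algorithm, deterministic or randomized, has competitive ratio at least $14/9$, and $14/9>R^*+5\cdot10^{-5}$. Thus no online algorithm is optimal both in the worst case and on every distribution, and the same holds for all sufficiently close approximations to the two optima.
\end{corollary}

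\section{Discussion}

The remark of Coffman, Garey and Johnson is a theorem once the distribution is allowed to vary. An algorithm that approaches the optimal competitive ratio must leave room in its bins for items that a stationary source will never send. The proven margin is small, but the true one may be much larger. If $R^*$ is close to the lower bound $1.54278$, then by Theorem~\ref{thm:lower} every optimal algorithm wastes about $11\%$ more bins than necessary on a sequence of items of size $3/20$. The argument does not apply to the uniform distribution on $(0,1]$, which is the setting of \cite{KL}.

We have not determined $R^*$, which now lies between $1.54278$ and $1.5555$. Our weights are nearly tight for items just above $1/7$, $1/5$ and $1/4$. More colours might improve the bound, at the price of more invariants.

Two further questions remain. The first is whether some universally optimal algorithm attains the ratio $14/9$. The second is whether the rule of Lemma~\ref{lem:minimax} can be replaced by one that is as simple to state and to run as Best Fit.

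\begin{thebibliography}{99}
\small

\bibitem{AD} D. Aldous and P. Diaconis. Longest increasing subsequences: from patience sorting to the Baik--Deift--Johansson theorem. \emph{Bull. Amer. Math. Soc.} 36 (1999).

\bibitem{ADKS} N. Ayyadevara, R. Dabas, A. Khan and K. V. N. Sreenivas. Near-optimal algorithms for stochastic online bin packing. ICALP 2022. arXiv:2205.03622.

\bibitem{AH} J. Balogh, J. B\'ek\'esi, G. D\'osa, L. Epstein and A. Levin. A new and improved algorithm for online bin packing. ESA 2018. arXiv:1707.01728.

\bibitem{LB} J. Balogh, J. B\'ek\'esi, G. D\'osa, L. Epstein and A. Levin. A new lower bound for classic online bin packing. \emph{Algorithmica} 83 (2021).

\bibitem{DSP} S. Bruchhold, F. Eberle, G. Moneftsis, M. Rau and A. Vesterlund. Online demand strip packing: absolute and asymptotic guarantees. arXiv:2612.02216 (2026).

\bibitem{CGJ} E. G. Coffman, M. R. Garey and D. S. Johnson. Approximation algorithms for bin packing: a survey. In \emph{Approximation Algorithms for NP-hard Problems}, PWS, 1997.

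\bibitem{Dil} R. P. Dilworth. A decomposition theorem for partially ordered sets. \emph{Ann. of Math.} 51 (1950).

\bibitem{HvS} S. Heydrich and R. van Stee. Beating the harmonic lower bound for online bin packing. ICALP 2016.

\bibitem{JDUGG} D. S. Johnson, A. Demers, J. D. Ullman, M. R. Garey and R. L. Graham. Worst-case performance bounds for simple one-dimensional packing algorithms. \emph{SIAM J. Comput.} 3 (1974).

\bibitem{KL} S. Kamali and A. L\'opez-Ortiz. An all-around near-optimal solution for the classic bin packing problem. arXiv:1404.4526 (2014).

\bibitem{LL} C. C. Lee and D. T. Lee. A simple on-line bin-packing algorithm. \emph{J. ACM} 32 (1985).

\bibitem{Martin} K. Martin. Tightening the online bin packing gap from both sides, and the limits of the current methods. arXiv:2610.32367 (2026).

\bibitem{RT} W. T. Rhee and M. Talagrand. On-line bin packing of items of random sizes, II. \emph{SIAM J. Comput.} 22 (1993).

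\bibitem{Seiden} S. S. Seiden. On the online bin packing problem. \emph{J. ACM} 49 (2002).

\bibitem{vV} A. van Vliet. An improved lower bound for on-line bin packing algorithms. \emph{Inform. Process. Lett.} 43 (1992).

\bibitem{Yao} A. C.-C. Yao. New algorithms for bin packing. \emph{J. ACM} 27 (1980).

\end{thebibliography}

\end{document}
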